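\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\IC}{\mathcal{I}}
\newcommand{\JC}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\bg}{\mathfrak{b}}
\newcommand{\gog}{\mathfrak{g}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\mult}{mult}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{quei}[thmi]{Question}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
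\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title[Seshadri constants on hyperk\"ahler manifolds]{Asymptotic maximality of Seshadri constants on hyperk\"ahler manifolds of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J42, 14C20, 14C30, 53C26}

\begin{document}

\begin{abstract}
This paper is concerned with the Seshadri constants of projective hyperk\"ahler manifolds of Picard number one. On K3 surfaces these constants are known to stay close to the upper bound imposed by the volume, and one may ask whether the same happens in higher dimension. We show that it does. We begin by proving that every subvariety whose degree is not too large is trianalytic. We then show that a curve with small Seshadri ratio is contained in a subvariety of small degree. Together, these facts determine the Seshadri constant of every such manifold along every finite subscheme, up to an error which saves a power of the degree. In particular, on manifolds of $K3^{[n]}$ type, Nagata's inequality holds asymptotically for any fixed number of points, with no generality assumption on the points or, beyond its Picard number, on the manifold.
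\end{abstract}

\maketitle

\section*{Introduction}

Our goal is to determine, up to a term of lower order, the Seshadri constants of projective hyperk\"ahler manifolds of Picard number one. Let $L$ be an ample line bundle on a projective manifold of dimension $N$, and let $Z$ be a finite subscheme of multiplicity $e(Z)$, so that $e(Z)=r$ if $Z$ consists of $r$ reduced points. The Seshadri constant of $L$ along $Z$ satisfies the \emph{volume bound}
\[
\eps(L;Z)\leq \bigl(L^N/e(Z)\bigr)^{1/N},
\]
and a basic problem, going back to Nagata, is to decide how far this is from an equality. For hyperk\"ahler manifolds we prove that, asymptotically, the only obstruction comes from the \emph{absolutely trianalytic} subvarieties. These are the subvarieties which remain analytic for all the complex structures attached to any Ricci-flat K\"ahler metric. We write $q$ for the Beauville--Bogomolov--Fujiki form.

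\begin{thmi}\label{mainintro}
Fix a deformation class of hyperk\"ahler manifolds of dimension $2n$ and second Betti number $b$, and put $\gamma=1/(2nb^3)$. There is a constant $C$ with the following property. Let $X$ be a manifold in this class with $\Pic(X)=\Z L$ and $L$ ample. Then for every non-empty finite subscheme $Z\subset X$ there is an absolutely trianalytic subvariety $V\subseteq X$ of dimension $k>0$, meeting $Z$, such that
\[
\left(\frac{L^k\cdot V}{e(Z\cap V)}\right)^{1/k}-C\,q(L)^{\frac12-\gamma}\;\leq\;\eps(L;Z)\;\leq\;\left(\frac{L^k\cdot V}{e(Z\cap V)}\right)^{1/k}.
\]
One can take $V=X$ whenever $Z$ avoids a proper Zariski closed subset $\Sigma\subset X$, which does not depend on $Z$. If $X$ is of $K3^{[n]}$ type, then $\Sigma$ is empty.
\end{thmi}

The number $(L^{2n})^{1/2n}$ is a constant multiple of $q(L)^{1/2}$. Hence, for subschemes of bounded multiplicity outside $\Sigma$, the ratio between $\eps(L;Z)$ and the volume bound tends uniformly to $1$ as the degree grows. The set $\Sigma$ cannot be dispensed with, as fourfolds of generalized Kummer type show (Example \ref{kummer}).

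One reason to look for such a statement is the following problem, for whose background we refer to \cite{Primer}.

\begin{quei}\label{q1}
Let $X$ be a projective manifold of Picard number one, whose ample generator $L$ has large degree. Are the Seshadri constants of $L$ close to the volume bound?
\end{quei}

For surfaces much is known. Steffens \cite{Steffens} proved that $\eps(L;x)\geq\lfloor\sqrt{L^2}\rfloor$ at a very general point, and there are versions for several points (see \cite{Hanumanthu}). On K3 surfaces, Knutsen \cite{Knutsen} showed that $\sqrt{L^2}-\eps(L;x)$ is bounded by an absolute constant at every point. These arguments use that a curve on a surface is a divisor, and they do not carry over to higher dimension.

In arbitrary dimension, the recent preprints \cite{OAI1,OAI2} show that the volume bound is attained at $r$ very general points, once $r$ exceeds a threshold depending on $(X,L)$. This gives no information on a single point, or on a fixed number of points when the degree grows. For one very general point, the method of Ein, K\"uchle and Lazarsfeld \cite{EKL} bounds $\eps(L;x)$ from below in terms of the degrees of the subvarieties through $x$, but it loses a factor equal to the dimension. On hyperk\"ahler manifolds, the closest results we know of concern very ampleness on the general member of the two standard series \cite{Pilastro}, and the positivity of twisted cotangent bundles \cite{AH}. Theorem \ref{mainintro} answers Question \ref{q1} for hyperk\"ahler manifolds of every deformation class, known or unknown.

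A second reason comes from symplectic geometry.

\begin{quei}\label{q2}
How much of the volume of a hyperk\"ahler manifold, endowed with a K\"ahler form, can be filled by $r$ disjoint symplectic balls of equal size?
\end{quei}

Entov and Verbitsky \cite{EV} proved that there is no obstruction other than the volume, provided that the K\"ahler class is not proportional to a rational one. They deform to non-algebraic manifolds, in which no proper subvariety of positive dimension passes through a very general point. Our Theorem \ref{degrees} is a quantitative substitute for this property on projective manifolds. It leads to the following statement, whose last part concerns the rational case of Question \ref{q2}.

\begin{cori}\label{corintro}
Let $L$ be a primitive ample line bundle on a manifold $X$ of the given deformation class, and let $r\geq1$. Put $\rho=(L^{2n}/r)^{1/2n}$ and $t=\rho-C\,q(L)^{1/2-\gamma}$, and assume that $t>0$. In \textup{1)} and \textup{2)}, assume that $\Pic(X)=\Z L$, and let $x_1,\dots,x_r$ be any distinct points outside $\Sigma$.
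\begin{itemize}
\item[1)] Every divisor $D\in|kL|$ satisfies $\sum_i\mult_{x_i}D\leq kr\rho\,(\rho/t)^{2n-1}$.
\item[2)] Points of multiplicity $m$ at $x_1,\dots,x_r$ impose independent conditions on $|kL|$ as soon as $m+2n-1<kt$.
\item[3)] For any Picard number and any K\"ahler form $\omega\in c_1(L)$, every fraction smaller than $(t/\rho)^{2n}$ of the volume of $(X,\omega)$ can be filled by $r$ disjoint symplectic balls of equal size.
\end{itemize}
\end{cori}

Our results are asymptotic. We do not decide whether the volume bound is attained exactly at a very general point, we do not compute $C$, and we have not tried to optimize $\gamma$.

The plan of the paper is the following.

Section \ref{sprel} collects the standard facts that we need, and deduces Corollary \ref{corintro} from Theorem \ref{mainintro}.

Section \ref{stensor} involves only the Hodge structure on $H^2(X,\Z)$. Using Kempf's theory of instability \cite{Kempf}, we show that an integral Hodge tensor cannot be short. Moreover, a symmetric one which does not vanish on $L$ is either a multiple of a power of $q$ or determines $L$, and in the second case it is long.

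In Section \ref{ssub} we apply this to the intersection form of a subvariety, and we describe the subvarieties of small degree with the help of Verbitsky's work \cite{V95,V98,V99}.

Section \ref{scurves} deals with arbitrary projective manifolds with trivial canonical bundle. It contains a version of the method of Demailly \cite{Demailly}, in the algebraic form due to Ein, Lazarsfeld and Nakamaye \cite{ELN}. This method requires a bound on the negativity of the tangent bundle, which we obtain in terms of the Seshadri constants themselves.

The proof of Theorem \ref{mainintro} occupies Section \ref{sfinal}.

\section{Preliminaries and Notations}\label{sprel}

We work over $\C$. Subvarieties and curves are closed, reduced and irreducible. Pull-backs of $L$ are often denoted again by $L$.

\begin{dfn}[Seshadri constants]\label{defsesh}
Let $L$ be an ample line bundle on a projective manifold $Y$ of dimension $N$, and let $Z$ be a non-empty finite subscheme with ideal $\IC$. Its multiplicity is
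\[
e(Z)=\lim_{m\to\infty}N!\,\operatorname{length}(\OC_Y/\IC^m)/m^N .
\]
For a subvariety $V$ we define $e(Z\cap V)$ in the same way from the ideal $\IC\OC_V$ on $V$. This number does not change when $V$ is replaced by its normalization. Let $\pi\colon Y'\to Y$ be a birational morphism from a projective manifold, which is an isomorphism outside $Z$, such that $\IC\OC_{Y'}=\OC(-E)$ is invertible. We set
\[
\eps(L;Z)=\sup\{t\geq0\mid \pi^*L-tE\text{ is nef}\},\qquad \eps(L)=\inf_{x\in Y}\eps(L;x)>0 .
\]
\end{dfn}

If $V$ has dimension $k>0$ and meets $Z$, the degree of $\pi^*L-tE$ on its strict transform is $L^k\cdot V-e(Z\cap V)t^k$. Moreover $-E$ is nef on the fibres of $\pi$. Therefore
\begin{equation}\label{upper}
\eps(L;Z)\leq\left(\frac{L^k\cdot V}{e(Z\cap V)}\right)^{1/k},
\qquad
\eps(L;Z)=\inf_\Gamma\frac{L\cdot \Gamma}{e(Z\cap \Gamma)},
\end{equation}
where $\Gamma$ runs over the curves meeting $Z$. We call $L\cdot\Gamma/e(Z\cap\Gamma)$ the \emph{Seshadri ratio} of $\Gamma$.

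\begin{nota}
Let $\xi$ be the tautological class on the bundle $\PR(T_Y)$ of one-dimensional quotients of $T_Y$. For $a\geq0$, we say that $T_Y\langle aL\rangle$ is \emph{nef} if $\xi+aL$ is nef. This means that $\deg Q+a\deg f^*L\geq0$ for every morphism $f$ from a smooth projective curve to $Y$ and every invertible quotient $Q$ of $f^*T_Y$. In this case $\xi+a'L$ is ample for all $a'>a$.
\end{nota}

A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$ (see \cite{Beauville,HuyBasic}). Let $2n$ be its dimension. The lattice $\Lambda=H^2(X,\Z)$ carries an integral form $q$ of signature $(3,b-3)$, and Fujiki's relation $\alpha^{2n}=c_X\,q(\alpha)^n$ holds. The plane spanned by $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$ is positive definite, and its orthogonal complement is $H^{1,1}(X,\R)$.

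By Yau's theorem, each K\"ahler class contains the form $\omega$ of a Ricci-flat metric $g$. This metric is real analytic and has holonomy $\operatorname{Sp}(n)$. It is K\"ahler for three complex structures $I,J,K$ satisfying the quaternion relations, where $I$ is the given one. After scaling $\sigma$ we have $\sigma=\omega_J+i\omega_K$. The classes of $\omega,\omega_J,\omega_K$ are pairwise $q$-orthogonal and have the same square.

\begin{nota}\label{setup}
From now on we fix a deformation class, and hence $n$, $(\Lambda,q)$ and $c_X$. The letters $c,C$ denote positive constants which depend only on these data, and which may change from line to line. Unless otherwise stated, $X$ is a manifold in this class with $\Pic(X)=\Z L$ and $L$ ample. We identify $H^2(X,\Z)$ with $\Lambda$ and put
\[
d=q(L)\geq1,\qquad T=L^\perp\subset\Lambda_\Q,\qquad \kappa=1/b^3 .
\]
The \emph{Hodge circle} $h\subset\SO(\Lambda_\R)$ is the group which rotates the plane $\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$ and fixes $H^{1,1}(X,\R)$ pointwise.
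\end{nota}

\begin{lem}\label{basic}
\textup{1)} The K\"ahler cone of $X$ is the component of $\{\alpha\in H^{1,1}(X,\R)\mid q(\alpha)>0\}$ which contains $L$.

\textup{2)} Let $S\subset\Lambda_\Q$ be a non-zero subspace such that $S_\R$ is $h$-stable. Then $S$ is not isotropic, and if $S\subseteq T$ then $S=T$.
\end{lem}

\begin{proof}
By Huybrechts and Boucksom \cite{HuyCone,Boucksom}, a class in this component is K\"ahler if it is positive on all rational curves. The class of a curve is a rational Hodge class, so it is a positive multiple of $q(L,\cdot)$. This linear form is positive on the whole component, which proves 1).

In 2), the space $S_\R$ either contains the positive plane $\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$ or lies in $H^{1,1}(X,\R)$. In the second case $S=\Q L$. Thus $S$ is never isotropic. If $S\subseteq T$ we are in the first case, so $S^\perp\cap T$ is of type $(1,1)$ and therefore zero.
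\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro}, assuming Theorem \ref{mainintro}]
Let $\Pic(X)=\Z L$, and let $E=\sum E_i$ be the exceptional divisor of the blow-up of the points $x_i$. By the theorem $L-tE$ is nef, so $L-t'E$ is ample for $0<t'<t$. Intersecting the strict transform of $D$ with $(L-tE)^{2n-1}$ gives 1). The canonical divisor of the blow-up is $(2n-1)E$, so 2) follows from Kodaira vanishing for $kL-mE$.

By \cite{MP}, the ampleness of $L-t'E$ implies that $r$ disjoint balls of any capacity smaller than $t'$ embed symplectically in $(X,\omega)$. Balls of capacity $t'$ account for the fraction $(t'/\rho)^{2n}$ of the volume, and 3) follows in Picard number one. In general, a very general small deformation of $(X,L)$ has Picard group $\Z L$ by the local Torelli theorem, and it is symplectomorphic to $(X,\omega)$ by Moser's theorem.
\end{proof}

\section{On the norm of an integral Hodge tensor}\label{stensor}

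\begin{dfn}[The Hodge norm]
Let $\Pi\subset\Lambda_\R$ be the positive three-dimensional space spanned by $L$, $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$. For $\alpha\in\Pi$ and $\alpha'\in\Pi^\perp$ we put
\[
\|\alpha+\alpha'\|^2=q(\alpha)-q(\alpha').
\]
This is a Euclidean norm, and $\|L\|=\sqrt d$. A \emph{tensor lattice} is a lattice $M$ built from $\Lambda$ by taking duals, tensor products and exterior powers. We give $M_\R$ the induced Euclidean norm, so that the covolume of a sublattice in its real span is the norm of a generator of its top exterior power. An element of $M$ is \emph{Hodge} if it is fixed by $h$.
\end{dfn}

\begin{rmk}\label{conj}
The group $\SO(\Lambda_\R)$ acts transitively on the positive three-dimensional subspaces. Hence the Hodge norms of all the manifolds $X$ are translates of a single norm. In particular the covolume of a tensor lattice, and the norm of a given $\SO(\Lambda_\R)$-equivariant multilinear map, do not depend on $X$. Only finitely many tensor lattices will occur, so we allow the constants to depend on them.
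\end{rmk}

There is no uniform lower bound for the norm of an arbitrary non-zero vector of $\Lambda$. For Hodge elements there is one.

\begin{lem}\label{gap}
Every non-zero Hodge element $w$ of a tensor lattice $M$ satisfies $\|w\|\geq c$.
\end{lem}

\begin{proof}
Let $G$ be the algebraic group $\SO(\Lambda_\Q)$. Choose homogeneous generators $f_1,\dots,f_s$, of positive degree and with integer coefficients, for the algebra of $G$-invariant polynomials on $M_\Q$.

Suppose that they all vanish at $w$, so that $0$ lies in the closure of the orbit of $w$. Kempf's theorem \cite[Corollary 3.5 and Theorem 4.2]{Kempf} then provides a one-parameter subgroup $\lambda$ of $G$, defined over $\Q$, such that $\lim_{z\to0}\lambda(z)w=0$ and such that the parabolic subgroup of $\lambda$ contains the stabilizer of $w$. Let $S\subset\Lambda_\Q$ be the highest weight space of $\lambda$. Its weight is positive, so $S$ is isotropic. It is preserved by the parabolic subgroup, hence by $h$. This contradicts Lemma \ref{basic}.

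Thus some $f_i(w)$ is a non-zero integer. Since $f_i$ is invariant, Remark \ref{conj} gives $1\leq|f_i(w)|\leq C\|w\|^{\deg f_i}$.
\end{proof}

\begin{lem}\label{kernel}
Let $\varphi\colon M\to M'$ be a homomorphism of tensor lattices which commutes with $h$ and has rank $\ell$. Let $w$ be a generator of the top exterior power of $\ker\varphi$. Then $w$ is Hodge and $\|w\|\leq C\|\varphi\|^\ell$.
\end{lem}

\begin{proof}
The real spans of the kernel and of the image are $h$-stable. A circle acts trivially on a real line, so the generators of their top exterior powers are Hodge. We regard $M/\ker\varphi$ as a lattice in the orthogonal complement of the kernel. Lemma \ref{gap}, applied to $\ext^\ell M'$, gives
\[
c\leq\covol\varphi(M)\leq\|\varphi\|^\ell\,\covol(M/\ker\varphi)=\|\varphi\|^\ell\,\frac{\covol M}{\|w\|}.\qedhere
\]
\end{proof}

\begin{prop}\label{dichotomy}
Let $1\leq k\leq2n$, and let $P\in(\Lambda^\vee)^{\otimes k}$ be a symmetric Hodge form with $P(L,\dots,L)\neq0$. Then at least one of the following holds:
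\begin{itemize}
\item $k$ is even and the polynomial $P(\alpha,\dots,\alpha)$ is a constant multiple of $q(\alpha)^{k/2}$;
\item $\|P\|\geq c\,d^{\kappa}$.
\end{itemize}
\end{prop}

\begin{proof}
We identify $\ext^2\Lambda_\R$ with the Lie algebra of $\SO(\Lambda_\R)$ by the rule $(x\wedge y)v=q(y,v)x-q(x,v)y$. Let $\gog$ be the kernel of
\[
\varphi_1\colon\ext^2\Lambda\longrightarrow(\Lambda^\vee)^{\otimes k},\qquad A\longmapsto A\cdot P .
\]
This map commutes with $h$, and $\|\varphi_1\|\leq C\|P\|$. The space $\gog_\R$ is the Lie algebra of the stabilizer of $P$, so it contains the infinitesimal generator $\Theta$ of $h$. The subspace $\gog_\Q L$ is contained in $T$, and its real span is $h$-stable. By Lemma \ref{basic} there are two cases.

\smallskip
a) \emph{$\gog_\Q L=T$.} Then the vectors $\exp(A)L$, with $A\in\gog_\R$, fill a neighbourhood of $L$ in the real quadric $\{q=d\}$. The polynomial $P(\alpha,\dots,\alpha)$ is a non-zero constant on this neighbourhood. By homogeneity its square is a non-zero multiple of $q^k$ on an open set, hence everywhere. Since $q$ is irreducible, the first alternative holds.

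\smallskip
b) \emph{$\gog_\Q L=0$.} A vector of $\Lambda$ which is killed by $\gog$ is killed by $\Theta$, so it is of type $(1,1)$. Therefore the vectors of $\Lambda$ killed by $\gog$ are exactly the multiples of $L$. Let $A_1,\dots,A_m$ be a basis of $\gog$, put $w=A_1\wedge\dots\wedge A_m$, and consider
\[
\varphi_2\colon\Lambda\longrightarrow\ext^{m-1}\bigl(\ext^2\Lambda\bigr)\otimes\Lambda,\qquad
v\longmapsto\sum_{i=1}^m(-1)^i\,(A_1\wedge\dots\widehat{A_i}\dots\wedge A_m)\otimes A_iv .
\]
The right-hand side is an equivariant bilinear function of $(w,v)$. Hence $\varphi_2$ commutes with $h$ and $\|\varphi_2\|\leq C\|w\|$. Its kernel is $\Z L$. Two applications of Lemma \ref{kernel} give
\[
\sqrt d=\|L\|\leq C\|w\|^{b-1}\leq C\|P\|^{(b-1)\operatorname{rk}\varphi_1}.
\]
Now $(b-1)\operatorname{rk}\varphi_1\leq b^3/2$, and $\|P\|\geq c$ by Lemma \ref{gap}. Therefore $\sqrt d\leq C\|P\|^{b^3/2}$, which is the second alternative.
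\end{proof}

\section{Subvarieties of small degree}\label{ssub}

\begin{dfn}
To a subvariety $V\subseteq X$ of dimension $k>0$ we attach the form
\[
P_V(\alpha_1,\dots,\alpha_k)=\int_V\alpha_1\cdots\alpha_k .
\]
It is integral and symmetric. It is also Hodge, because the integral vanishes on classes of type different from $(k,k)$. We say that $V$ is \emph{exceptional} if $k$ is even and $P_V(\alpha,\dots,\alpha)$ is a constant multiple of $q(\alpha)^{k/2}$. By Fujiki's relation, $X$ itself is exceptional.
\end{dfn}

\begin{lem}\label{volume}
For every subvariety $V$ of dimension $k>0$ we have $\|P_V\|\leq C\,d^{-k/2}\,L^k\cdot V$.
\end{lem}

\begin{proof}
Let $\omega\in c_1(L)$ be the Ricci-flat K\"ahler form, and let $\sigma=\omega_J+i\omega_K$. Choose an orthogonal basis $\alpha_4,\dots,\alpha_b$ of $\Pi^\perp$ with $q(\alpha_j)=-d$. The classes $L,\omega_J,\omega_K,\alpha_4,\dots,\alpha_b$, divided by $\sqrt d$, form an orthonormal basis for the Hodge norm. For reasons of type it is therefore enough to prove that
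\begin{equation}\label{entries}
\left|\int_V(\sigma\bar\sigma)^m\,\alpha_{j_1}\cdots\alpha_{j_l}\,L^{k-2m-l}\right|\leq C\,L^k\cdot V .
\end{equation}

The pointwise norm of $\sigma$ depends only on $n$. Hence $|(\sigma\wedge\bar\sigma)^m|\leq C\omega^{2m}$ on every complex $2m$-dimensional subspace of a tangent space of $X$. A product $\eta$ of $k-2m$ K\"ahler forms is, at each point, a non-negative combination of forms $\bigwedge_s i\,u_s\wedge\bar u_s$ with $u_s$ of type $(1,0)$. Multiplying by such a form amounts to restricting to the common kernel of the $u_s$. It follows that
\[
|(\sigma\wedge\bar\sigma)^m\wedge\eta|\leq C\,\omega^{2m}\wedge\eta
\]
on the smooth locus of $V$.

By Lemma \ref{basic} the classes $\eta_j^\pm=L\pm\frac12\alpha_j$ are K\"ahler. They satisfy $\eta_j^+-\eta_j^-=\alpha_j$ and $\eta_j^++\eta_j^-=2L$. So the left-hand side of \eqref{entries} is at most
\[
C\sum_{\pm}\int_V\eta_{j_1}^\pm\cdots\eta_{j_l}^\pm\,L^{k-l}=2^l\,C\,L^k\cdot V,
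\]
where the sum runs over all choices of signs.
\end{proof}

Since $P_V(L,\dots,L)>0$, Lemma \ref{gap} and Proposition \ref{dichotomy} apply to $P_V$. Together with Lemma \ref{volume} they give the following.

\begin{thm}\label{degrees}
There is a constant $c_0>0$, depending only on the deformation class, such that every subvariety $V\subseteq X$ of dimension $k>0$ satisfies $L^k\cdot V\geq c_0\,d^{k/2}$. If $V$ is not exceptional, then
\[
L^k\cdot V\geq c_0\,d^{k/2+\kappa}.
\]
\end{thm}

We now turn to the geometry of exceptional subvarieties. The next proposition is essentially due to Verbitsky (see \cite{V95,V98,V99} and \cite{SV,EV}); we indicate how it applies with our definition.

\begin{prop}\label{exceptional}
\textup{1)} An exceptional subvariety $V$ is absolutely trianalytic.

\textup{2)} Its normalization $\nu\colon\widetilde V\to V\subseteq X$ is a projective manifold with trivial canonical bundle, and $T_{\widetilde V}$ is a direct summand of $\nu^*T_X$.

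\textup{3)} The union of the exceptional subvarieties $V\neq X$ whose degree is at most a given number is not Zariski dense in $X$.

\textup{4)} If $X$ is of $K3^{[n]}$ type, it has no exceptional subvariety other than itself.
\end{prop}

\begin{proof}
1) Fix any K\"ahler class, and let $k=\dim V$. The classes of $\omega$ and $\omega_J$ have the same square, so
\[
\int_V\omega_J^k=\int_V\omega^k=k!\operatorname{vol}(V).
\]
This is the equality case of Wirtinger's inequality for $J$. Hence the tangent spaces of the smooth locus of $V$ are stable under $J$, and so they are quaternionic. The singular locus has real dimension at most $2k-2$. By Shiffman's extension theorem \cite{Shiffman}, $V$ is analytic for all the induced complex structures.

2) By Verbitsky's desingularization theorem \cite{V99}, the normalization of a trianalytic subvariety is smooth and $\nu$ is an immersion. By continuity, $T_{\widetilde V}\subset\nu^*T_X$ is quaternionic at every point. Since $\sigma(u,v)=g(Ju,v)+i\,g(Ku,v)$, the $\sigma$-orthogonal of a quaternionic subspace coincides with its metric orthogonal. Thus $\nu^*\sigma$ is a symplectic form on $\widetilde V$, and the $\sigma$-orthogonal of $T_{\widetilde V}$ is a holomorphic complement.

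3) The subvarieties in question belong to finitely many components of the Chow variety, on each of which $P_V$ is constant. If their union were dense, some irreducible family of them would dominate $X$. After cutting the base with general hyperplanes, we may assume that the total space is generically finite over $X$. Then a small open set $U\subset X$ is foliated by pieces of exceptional subvarieties.

Let $F\subset T_U$ be the tangent bundle of this foliation. As in 2), its metric orthogonal is its $\sigma$-orthogonal, so it is holomorphic. The orthogonal projection onto $F$ is thus holomorphic and self-adjoint, and hence parallel. Because the metric is real analytic, the holonomy algebra of $U$ equals that of $X$ \cite[Chapter II, Theorem 10.8]{KN}. This algebra is $\mathfrak{sp}(n)$, which acts irreducibly, and we have a contradiction.

4) By 1), an exceptional subvariety survives on every fibre of every twistor family through $X$. Under the isomorphism $H^1(X,T_X)\cong H^{1,1}(X)$, the tangent directions of these families are the K\"ahler classes, which form an open subset of $H^{1,1}(X,\R)$. A proper analytic subset of the local deformation space can contain the twistor germs only for a set of classes of measure zero. So some twistor family contains very general deformations of $X$. By \cite[Theorem 1.1]{V98}, a very general manifold of $K3^{[n]}$ type has no proper subvariety of positive dimension.
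\end{proof}

\begin{nota}\label{sigma}
We denote by $\Sigma$ the Zariski closure of the union of all exceptional subvarieties $V\neq X$ with $L^k\cdot V<c_0\,d^{k/2+\kappa}$, where $k=\dim V$. By Proposition \ref{exceptional}, $\Sigma\neq X$, and $\Sigma$ is empty if $X$ is of $K3^{[n]}$ type.
\end{nota}

\begin{exa}\label{kummer}
On a fourfold of generalized Kummer type one has $\alpha^4=9q(\alpha)^2$, so the volume bound at one point is $\sqrt{3d}$. Every such fourfold contains K3 surfaces $V$ with $\alpha^2\cdot V=2q(\alpha)$; they are fixed by involutions acting trivially on $H^2$ (see \cite{HT}). At a point $x$ of one of these surfaces, \eqref{upper} gives $\eps(L;x)\leq\sqrt{2d}$.
\end{exa}

\section{On curves with small Seshadri ratio}\label{scurves}

In this section $Y$ is any projective manifold of dimension $N\geq2$ with trivial canonical bundle, and $L$ is any ample line bundle on $Y$. We first show that the Seshadri constants control the tangent bundle.

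\begin{lem}\label{tangent}
The twisted bundle $T_Y\langle aL\rangle$ is nef for $a=(2N+2)/\eps(L)$.
\end{lem}

\begin{proof}
Let $f\colon \Gamma\to Y$ be a morphism from a smooth projective curve, and let $Q$ be an invertible quotient of $f^*T_Y$. Put $S=Q^\vee\subset f^*\Omega_Y$ and $R=f^*\Omega_Y/S$. Since $K_Y$ is trivial, $\deg R=\deg Q$.

Let $\IC$ be the ideal of the graph of $f$ in $\Gamma\times Y$, so that $\IC/\IC^2=f^*\Omega_Y$. Let $\JC$ be the ideal between $\IC^2$ and $\IC$ with $\JC/\IC^2=S$. For $w\geq1$ we set
\[
\mathcal F_w=\sum_{2i+j\geq w}\JC^i\IC^j\supseteq\IC^w .
\]
Locally $\IC=(y_1,\dots,y_N)$ and $\JC=(y_1)+\IC^2$, and $\mathcal F_w$ is generated by the monomials $y_1^{i_1}\cdots y_N^{i_N}$ with $2i_1+i_2+\dots+i_N\geq w$. Hence
\[
\mathcal E=\operatorname{pr}_{1*}\bigl(\operatorname{pr}_2^*L^{\otimes k}\otimes\OC/\mathcal F_w\bigr)
\]
is a vector bundle on $\Gamma$. Filtering it first by the powers of $\IC$ and then by those of $S$, we find the graded pieces
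\[
f^*L^{\otimes k}\otimes S^{\otimes i}\otimes\operatorname{Sym}^jR,\qquad 2i+j<w .
\]
The slope of $\mathcal E$ is therefore the average of
\[
k\deg f^*L+\Bigl(\frac{i_2+\dots+i_N}{N-1}-i_1\Bigr)\deg Q
\]
over the non-negative integer points of the simplex $2i_1+i_2+\dots+i_N<w$. The barycentre of this simplex is $\frac{w}{N+1}(\frac12,1,\dots,1)$. So the slope equals
\[
k\deg f^*L+\frac{w}{2N+2}\deg Q+o(w).
\]

Fix a point $x\in f(\Gamma)$ and a rational number $0<u<\eps(L)$, and take $w=ku$ with $k$ large and divisible. By \cite[Theorem 5.1.17]{PAG}, the sections of $L^{\otimes k}$ generate the $w$-jets at $x$. Hence $\mathcal E$ is generically generated by global sections, and its slope is non-negative. We conclude by letting $k\to\infty$ and then $u\to\eps(L)$.
\end{proof}

The next proposition follows the method of \cite{Demailly,ELN}. We give the proof, because we need arbitrary finite subschemes and the precise dependence on $a$ and $\beta$.

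\begin{prop}\label{differentiation}
Assume that $T_Y\langle aL\rangle$ is nef. Let $Z\subset Y$ be a finite subscheme, and let $\Gamma$ be a curve meeting $Z$, with Seshadri ratio $s$. Let $\beta,t>0$ be real numbers such that
\[
t>\beta+(1+a\beta)s\qquad\text{and}\qquad e(Z)\,t^N<L^N .
\]
Then $\Gamma$ is contained in a subvariety $V$ of some codimension $p$, with $1\leq p\leq N-1$, such that
\[
L^{N-p}\cdot V\leq2\left(\frac{N(1+a\beta)}{\beta}\right)^{p}e(Z)\,t^N .
\]
\end{prop}

\begin{proof}
Decreasing $t$ slightly, we may assume that it is rational. Choose $a'>a$ and $\delta>e(Z)t^N$ such that
\begin{equation}\label{choices}
t>\beta+(1+a'\beta)s\qquad\text{and}\qquad\Bigl(\frac{1+a'\beta}{1+a\beta}\Bigr)^N\delta\leq2\,e(Z)\,t^N .
\end{equation}
Fix $r$ such that $L^{\otimes r}$ is very ample.

We use the notation of Definition \ref{defsesh}. For an integer $k$ with $kt\in\Z$, let
\[
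W=H^0\bigl(Y',k(\pi^*L-tE)\bigr)\subseteq H^0(Y,L^{\otimes k}),
\]
and let $\ag\subset\OC_Y$ be the base ideal of $W$. Since $W$ contains $H^0(Y,L^{\otimes k}\otimes\IC^{kt})$, the class $\pi^*L-tE$ has volume at least $L^N-e(Z)t^N>0$. Let $M$ be the free part of $W$ on a resolution of $\ag$. By Fujita's theorem \cite[Theorem 11.4.11]{PAG}, the volume is the upper limit of $M^N/k^N$. We can therefore choose $k$ arbitrarily large with $W\neq0$ and
\begin{equation}\label{fujita}
M^N\geq k^N(L^N-\delta).
\end{equation}
The ideal $\ag$ lies in the integral closure of $\IC^{kt}$. By the Brian\c{c}on--Skoda theorem (see \cite[Section 9.6]{PAG}) we have $\ag\subseteq\IC^{kt-N}$.

Put $w=\lfloor k\beta/N\rfloor$, $l=\lfloor ka'\beta\rfloor$ and $k'=k+l$. Let $\ag_i$ be the ideal generated by the derivatives of order at most $i$ of the local sections of $\ag$. Then $\ag_i\subseteq\IC^{kt-N-i}$.

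\smallskip
\emph{Step 1: for large $k$, the sheaf $\ag_i\otimes L^{\otimes k'}$ is globally generated for all $i\leq Nw$.}
Let $\mathcal D^i$ be the bundle of differential operators of order at most $i$ on $L^{\otimes k}$. It has a filtration with quotients $\operatorname{Sym}^jT_Y$, $0\leq j\leq i$. The image of the evaluation map $\mathcal D^i\otimes W\to L^{\otimes k}$ is $\ag_i\otimes L^{\otimes k}$. So it suffices to show that $\mathcal D^i\otimes L^{\otimes l}$ is globally generated.

The canonical class of $\PR(T_Y)$ is $-N\xi$. By Kodaira vanishing, $\operatorname{Sym}^jT_Y\otimes L^{\otimes m}$ has no higher cohomology when $m>a(j+N)$. For large $k$ we have $l-Nr>a(Nw+N)$. Hence $\mathcal D^i\otimes L^{\otimes l}$ is $0$-regular with respect to $L^{\otimes r}$, and so it is globally generated.

\smallskip
\emph{Step 2: the construction of $V$.}
On the normalization of $\Gamma$, a global section of $\ag_{Nw}\otimes L^{\otimes k'}$ vanishes along a divisor of degree at least $(kt-N-k\beta)\,e(Z\cap\Gamma)$. By \eqref{choices}, for large $k$ this exceeds $k'\,L\cdot\Gamma$. The section therefore vanishes on $\Gamma$. By Step 1, $\Gamma$ lies in the zero set of $\ag_{Nw}$.

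Choose successively irreducible components $V_j$ of the zero sets of the ideals $\ag_{jw}$, so that
\[
\Gamma\subseteq V_N\subseteq V_{N-1}\subseteq\dots\subseteq V_0\neq Y .
\]
For reasons of dimension, $V_j=V_{j+1}$ for some $j$. We put $V=V_j$ and $\bg=\ag_{jw}$, and we let $p$ be the codimension of $V$. Then $V$ is a component of the zero set $B$ of $\bg$. Moreover, every section of $\bg$ vanishes to order at least $w+1>k\beta/N$ at each point of $V$.

\smallskip
\emph{Step 3: the degree of $V$.}
On a common resolution of $\ag$ and $\bg$, write $M=kL-F$ and $M'=k'L-F'$, where $F\geq F'\geq0$ are the divisors defined by the two ideals. Both $M$ and $M'$ are base point free.

Let $H\subset Y$ be the intersection of $N-p$ general members of $|rL|$. It is smooth of dimension $p$, and it meets $V$ in $r^{N-p}\,L^{N-p}\cdot V$ points, which are isolated in $B\cap H$. Take $p$ general sections of $\bg\otimes L^{\otimes k'}$. They have exactly $r^{N-p}\,M'^p\cdot L^{N-p}$ common zeros on $H\setminus B$. Each point of $V\cap H$ is thus an isolated common zero on $H$, and its intersection multiplicity is at least $(w+1)^p$. Since $L$ is ample, the isolated zeros contribute at most the total intersection number \cite[Theorem 12.2]{Fulton}. We obtain
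\begin{equation}\label{bezout}
(k\beta/N)^p\,L^{N-p}\cdot V\leq k'^p\,L^N-M'^p\cdot L^{N-p}.
\end{equation}

In a product of nef classes, replacing a factor by a nef class which exceeds it by an effective divisor cannot decrease the product. Since $kL-M=F$ is effective, \eqref{fujita} gives $M^i\cdot L^{N-i}\geq k^i(L^N-\delta)$ for all $i$. Since $M'-(M+lL)=F-F'$ is effective, we get
\[
M'^p\cdot L^{N-p}\geq(M+lL)^p\cdot L^{N-p}\geq k'^p\,(L^N-\delta).
\]
The right-hand side of \eqref{bezout} is therefore at most $k'^p\delta\leq k^p(1+a'\beta)^p\delta$. The claim now follows from \eqref{choices}.
\end{proof}

\section{On the Seshadri constants in Picard number one}\label{sfinal}

We return to the setting of Notation \ref{setup}.

\begin{rmk}[Outline of the proof of Theorem \ref{mainintro}]
Proposition \ref{differentiation} will be used at two different scales. We first take $\beta=\eps(L)$. By Lemma \ref{tangent} the product $a\beta$ is then bounded, and the first inequality of Theorem \ref{degrees} gives the order of magnitude of $\eps(L)$, hence of $a$. We then take $\beta$ much smaller than $\sqrt d$, so that almost nothing is lost in differentiating. The resulting subvariety has larger degree, but by the second inequality of Theorem \ref{degrees} it is still exceptional. We can thus repeat the argument on its normalization, until we reach a subvariety whose own volume bound is nearly attained.
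\end{rmk}

\begin{prop}\label{uniform}
There is a constant $C_1$, depending only on the deformation class, such that $T_X\langle aL\rangle$ is nef for $a=C_1/\sqrt d$.
\end{prop}

\begin{proof}
Put $N=2n$ and $\eps=\eps(L)$. By Lemma \ref{tangent} it is enough to show that $\eps\geq c\sqrt d$. Choose a point $x$ and a curve through it with Seshadri ratio $s<2\eps$. Let
\[
Z=\{x\},\qquad a=(2N+2)/\eps,\qquad\beta=\eps,\qquad t=(4N+7)\eps .
\]
Then $t>\beta+(1+a\beta)s$. If $t^N\geq L^N=c_Xd^{N/2}$, we are done. Otherwise Proposition \ref{differentiation} provides a subvariety $V$ of dimension $k>0$ with $L^k\cdot V\leq C\eps^k$. By Theorem \ref{degrees} we have $L^k\cdot V\geq c_0d^{k/2}$, and the claim follows.
\end{proof}

We can now establish our main result. In view of \eqref{upper}, Proposition \ref{exceptional} and Notation \ref{sigma}, Theorem \ref{mainintro} follows from the next statement.

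\begin{thm}\label{main}
For every non-empty finite subscheme $Z\subset X$ there is an exceptional subvariety $V$ meeting $Z$, with $V=X$ or $V\subseteq\Sigma$, such that
\[
\left(\frac{L^k\cdot V}{e(Z\cap V)}\right)^{1/k}\leq\eps(L;Z)+C\,d^{\frac12-\gamma},
\]
where $k=\dim V$ and $\gamma=\kappa/2n$.
\end{thm}

\begin{proof}
Put $D=4n(1+C_1)$, and fix a constant $A\geq D$ with $c_XD/A<c_0$. We set
\[
a=C_1/\sqrt d,\qquad\beta=A\,d^{\frac12-\gamma}.
\]
If $\beta>\sqrt d$, the statement holds with $V=X$, because $(L^{2n})^{1/2n}\leq c_X^{1/2n}\beta$. We may thus assume that $\beta\leq\sqrt d$, so that $1+a\beta\leq1+C_1$.

By \eqref{upper} there is a curve $\Gamma$ meeting $Z$ with Seshadri ratio $s<\eps(L;Z)+\beta$. In particular $s\leq(c_X^{1/2n}+1)\sqrt d$, and so $as\leq C$. Hence
\begin{equation}\label{deft}
t:=2\beta+(1+a\beta)s\leq\eps(L;Z)+C\beta .
\end{equation}

Let us call a subvariety $V\subseteq X$ of dimension $k$ \emph{admissible} if it contains $\Gamma$ and
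\[
L^k\cdot V\leq(D/\beta)^{2n-k}\,L^{2n}.
\]
Clearly $X$ is admissible. An admissible subvariety $V\neq X$ satisfies
\[
L^k\cdot V\leq c_X(D/A)^{2n-k}\,d^{k/2+(2n-k)\gamma}<c_0\,d^{k/2+\kappa}.
\]
By Theorem \ref{degrees} it is exceptional, and by Notation \ref{sigma} it lies in $\Sigma$.

Let $V$ be an admissible subvariety of minimal dimension $k$. Since $V$ is exceptional, $k\geq2$. By \eqref{deft}, it remains to prove that $L^k\cdot V\leq e(Z\cap V)\,t^k$. Assume the contrary.

Let $\nu\colon\widetilde V\to V$ be the normalization, and let $\widetilde Z$ be the scheme-theoretic preimage of $Z$. Then $e(\widetilde Z)=e(Z\cap V)$, and $\nu^*L$ is ample of degree $L^k\cdot V$. By Propositions \ref{exceptional} and \ref{uniform}, $\widetilde V$ is a projective manifold with trivial canonical bundle, and $T_{\widetilde V}\langle aL\rangle$ is nef. Choose a curve $\widetilde\Gamma\subset\widetilde V$ which maps onto $\Gamma$. Its Seshadri ratio with respect to $\widetilde Z$ is again $s$, since numerator and denominator are both multiplied by the degree of $\widetilde\Gamma\to\Gamma$.

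All the hypotheses of Proposition \ref{differentiation} are now satisfied on $\widetilde V$. We obtain a subvariety $V'\supseteq\widetilde\Gamma$ of codimension $p\geq1$ in $\widetilde V$ with
\[
L^{k-p}\cdot V'\leq2\left(\frac{k(1+C_1)}{\beta}\right)^{p}L^k\cdot V\leq(D/\beta)^{2n-k+p}\,L^{2n}.
\]
As $\nu$ is finite, $\nu(V')$ is an admissible subvariety of dimension $k-p$. This contradicts the minimality of $k$ and proves the theorem.
\end{proof}

\end{document}
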